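\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{example}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\length}{\operatorname{length}}

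\begin{document}
\parskip=4pt
\baselineskip=14pt

\title[Singularities of Lagrangian fibers]{Special K\"ahler metrics and singularities of Lagrangian fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that, locally on the base, the Hausdorff distance between two fibers of a holomorphic Lagrangian fibration is at most a constant times the square root of their special K\"ahler distance. From this we obtain a sharp inequality between the Hilbert--Samuel multiplicity of a fiber at an arbitrary point and a density attached to the metric. It follows that in each dimension only finitely many Hilbert series occur for the local rings of fibers. For elliptic surfaces this finiteness is a consequence of Kodaira's classification. Our results apply in every dimension and over every point of the discriminant.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
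The singular points of the fibers of an elliptic fibration on a holomorphic symplectic surface can be read off from Kodaira's classification \cite{Kod:63}. There are infinitely many types of fibers, but only finitely many types of singular points, and the multiplicity of a fiber at a point is never more than $11$. In higher dimensions elliptic fibrations are replaced by Lagrangian fibrations, whose fibers have not been classified. This leaves the problem of whether the singular points of the fibers can be arbitrarily complicated in a fixed dimension. We solve this problem for the two basic numerical invariants of a singular point, the multiplicity and the Hilbert series.

Let $f: X \to B$ be a Lagrangian fibration of a K\"ahler manifold of dimension $2n$ over a smooth base, and let $F_b$ be the scheme-theoretic fiber over $b$. The manifolds $X$ and $B$ need not be compact or algebraic. Let $N(n)$ be the largest integer $\ell$ with $\varphi(\ell) \leq 2n$, where $\varphi$ is Euler's function. We prove that for all $b \in B$ and all $x \in F_b$,
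\begin{equation} \label{e.intro}
\mult(F_b,x) \ \leq \ \frac{2^n}{\Theta(b)} \ \leq \ (2N(n))^n .
\end{equation}
Here $\Theta(b)$ is a density defined by the special K\"ahler metric on the base. The first inequality is an equality in examples of every dimension, and the logarithm of the last term is asymptotic to that of the best possible bound. We deduce that for each $n$, only finitely many power series occur as the Hilbert series of a fiber at a point.

The main new ingredient is a metric estimate: the square of the distance from a point of $F_b$ to another fiber $F_{b'}$ is bounded by a constant times the special K\"ahler distance from $b$ to $b'$. The reason is that the symplectic form turns the velocity of a moving fiber into a closed holomorphic $1$-form $\alpha$. The current $i \alpha \wedge \bar\alpha \wedge [F]$ is then closed and positive, so it cannot concentrate in a small ball, and this limits how quickly a fiber can leave the ball. The argument requires no information about the singular fibers. We pass to multiplicities by restricting $f$ to a linear slice transverse to the tangent cone at $x$.

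Singular fibers of Lagrangian fibrations were studied by Matsushita \cite{Mat:01} and by Hwang and Oguiso \cite{HwOg:09}, \cite{HwOg:11}. Their results give a detailed description, modeled on Kodaira's, of the fibers over general points of the discriminant hypersurface. Our conclusions are less detailed, but hold over all points. For the Hitchin fibration, Hausel and Hitchin \cite{HaHi:22} use the $\C^*$-action to calculate the multiplicity of the zero fiber at very stable Higgs bundles. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS:25} prove that compact primitive symplectic varieties with Lagrangian fibrations form finitely many deformation classes in each dimension. That is a global statement, whereas \eqref{e.intro} is explicit and concerns an arbitrary neighborhood of a single fiber.

Several of our tools have precedents. The distance estimate is a holomorphic counterpart of inequalities in real symplectic topology which compare the Hausdorff distance with the Hofer distance (\cite{BaCo:07}, \cite{ChLe:23}); our proof does not use Floer theory. The special K\"ahler metric near the discriminant was studied by Hodge-theoretic methods in \cite{ToZh:20}, and what we need in this direction is a variant of Schmid's estimates \cite{Sch:73}. The condition $\varphi(\ell) \leq 2n$ was used in \cite{ArMa:18} and \cite{CaCe:18} to restrict the weights of $\C^*$-actions on special K\"ahler spaces. The filtration defining $\Theta(b)$ is modeled on that of Donaldson and Sun \cite{DoSu:17}.

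The paper is arranged as follows. Section \ref{s.preliminaries} collects facts about multiplicities, positive currents and Lagrangian fibrations. Section \ref{s.distance} proves the distance estimate (Theorem \ref{t.distance}). Section \ref{s.disc} bounds the special K\"ahler distance along a disc in terms of the monodromy. Section \ref{s.mult} defines the density and proves the results on multiplicities and Hilbert series (Theorems \ref{t.sharp} and \ref{t.finite}). Section \ref{s.examples} gives examples.

\section{Notation and preliminaries} \label{s.preliminaries}
We work with complex analytic spaces. The letters $c$ and $C$ denote positive constants, which may change from line to line.

\subsection{Multiplicities, Hilbert series, and slices}
Let $x$ be a point of a complex space $Z$, and let $\fm$ be the maximal ideal of $\co_{Z,x}$. We write $C_xZ$ for the tangent cone, which is the spectrum of $\bigoplus_j \fm^j/\fm^{j+1}$. We write $H(Z,x)$ for the Hilbert series of this graded ring, and $\mult(Z,x)$ for the Hilbert--Samuel multiplicity of $\co_{Z,x}$.

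\begin{Lem} \label{l.slice}
Let $Z$ be an $n$-dimensional germ at $0 \in \C^{2n}$, defined by functions $f_1, \ldots, f_n$. Let $Y$ be an $n$-dimensional linear subspace which meets $C_0Z$ only at $0$.

$(1)$ $\mult(Z,0) = \dim \co_{Y,0}/(f_1, \ldots, f_n)$.

$(2)$ There is a constant $C$ such that $|z| \leq C \dist(z,Z)$ for all $z \in Y$ near $0$.
\end{Lem}

\begin{proof}
(1) Let $J \subset \co_{Z,0}$ be generated by $n$ linear forms defining $Y$. These forms are a homogeneous system of parameters on $C_0Z$. By Nakayama's lemma, $J \fm^j = \fm^{j+1}$ for large $j$, so $J$ and $\fm$ have the same multiplicity \cite[Theorem 14.13]{Mts:86}. The ring $\co_{Z,0}$ is a complete intersection, hence Cohen--Macaulay, so the multiplicity of $J$ is $\dim \co_{Z,0}/J$ \cite[Theorem 17.11]{Mts:86}.

(2) Otherwise there are nonzero $z_j \in Y$ tending to $0$, and $z'_j \in Z$, such that $|z_j - z'_j|/|z_j| \to 0$. After passing to a subsequence, $z_j/|z_j|$ and $z'_j/|z'_j|$ tend to the same unit vector $v \in Y$. The initial form of any function in the ideal of $Z$ vanishes at $v$. Hence $v \in C_0Z$, a contradiction.
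\end{proof}

Since $C_0Z$ has dimension $n$, a general subspace $Y$ satisfies the hypothesis. We call such a $Y$ a slice to $Z$.

\subsection{Closed positive currents} \label{ss.currents}
Let $\BB(r)$ be the open ball of radius $r$ about $0$ in $\C^{2n}$, and let $\beta$ be the Euclidean K\"ahler form. We use three results of Lelong; see \cite[Ch.~III, Sections 2 and 5]{Dem:12}.

(L1) If $S$ is a closed positive current of bidimension $(p,p)$ on $\BB(r_0)$, then $r^{-2p} \int_{\BB(r)} S \wedge \beta^p$ is a nondecreasing function of $r \in (0,r_0]$.

(L2) If $F$ is a closed $n$-dimensional complex submanifold of $\BB(r)$ containing $0$, then $\int_F \beta^n \geq c\, r^{2n}$, where $c$ depends only on $n$.

(L3) The smooth locus of a pure-dimensional analytic subset of a complex manifold has finite volume in each compact subset of the manifold.

\subsection{Lagrangian fibrations} \label{ss.fibrations}
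Let $X$ be a connected complex manifold of dimension $2n$, with a K\"ahler form $\omega$ and a holomorphic symplectic form $\sigma$. Distances in $X$ are measured using $\omega$.

\begin{Def}
A Lagrangian fibration is a proper surjective holomorphic map $f: X \to B$ to an $n$-dimensional complex manifold, with connected fibers of dimension $n$, such that $\sigma$ restricts to zero on the smooth fibers.
\end{Def}

In the projective setting, the condition that all fibers have dimension $n$ follows from the others \cite{Mat:00}. This condition implies that $f$ is an open map. We write $F_b$ for the fiber over $b$, with its possibly nonreduced structure. The critical values of $f$ form a proper analytic subset $D$ of $B$, the discriminant, and we set $B^{\circ} = B \setminus D$. Since $B^{\circ}$ is connected, $\int_{F_b} \omega^n$ is independent of $b \in B^{\circ}$.

Let $b \in B^{\circ}$ and $u \in T_bB$. Lift $u$ to a vector $V$ at a point of $F_b$, and restrict the contraction $\iota_V \sigma$ to $F_b$. Since $F_b$ is Lagrangian, the result is independent of the lift. We obtain a holomorphic $1$-form $\alpha_u$ on $F_b$, which is closed because $F_b$ is compact K\"ahler. These forms trivialize the cotangent bundle of $F_b$. Hence $u \mapsto \alpha_u$ is an isomorphism $T_bB \to H^{1,0}(F_b)$, and $H^1(F_b,\Z)$ has rank $2n$.

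\subsection{The special K\"ahler metric}
The formula
\begin{equation} \label{e.metric}
\| u \|^2 = \int_{F_b} i \, \alpha_u \wedge \bar\alpha_u \wedge \omega^{n-1}
\end{equation}
defines a Hermitian metric on $B^{\circ}$. Up to a constant factor it is the special K\"ahler metric (see \cite{Fre:99}, \cite{Hit:99}). It depends on $\omega$ only through its cohomology class.

We call a continuous path $\gamma: [0,1] \to B$ admissible if its restriction to $(0,1)$ is a smooth path in $B^{\circ}$. Its length is $\int_0^1 \|\gamma'(s)\| \, ds \in [0,\infty]$. For $b, b' \in B$, let $d(b,b')$ be the infimum of the lengths of the admissible paths from $b$ to $b'$. The points $b$ and $b'$ are allowed to lie in $D$.

\section{The distance between fibers} \label{s.distance}
In this section we bound the distance between two fibers in terms of $d$. We do this by following the volume of the part of a moving fiber which lies in a small ball.

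\subsection{Estimates in small balls}
Fix a compact set $K \subset B$. Since $f^{-1}(K)$ is compact, there is an $r_0 > 0$ such that each $y \in f^{-1}(K)$ is the center of a holomorphic coordinate ball $\BB(r_0)$ on which
$$
C^{-1} \beta \leq \omega \leq C \beta,
$$
and on which the matrix of $\sigma$ and its inverse have norm at most $C$. Here $C$ is independent of $y$. We fix such a ball, and use the Euclidean metric for pointwise norms on it. All constants in this section depend only on $f$, $\omega$, $\sigma$ and $K$.

\begin{Lem} \label{l.ball}
Let $b \in B^{\circ}$, $u \in T_bB$, and $0 < r \leq r_0$. Then
$$
\int_{F_b \cap \BB(r)} |\alpha_u| \, \beta^n \leq C r^{2n-1} \| u \|.
$$
\end{Lem}

\begin{proof}
Applying (L1) to the current of integration $[F_b]$ gives
\begin{equation} \label{e.volume}
\int_{F_b \cap \BB(r)} \beta^n \leq C r^{2n} \int_{F_b} \omega^n \leq C r^{2n}.
\end{equation}
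The current $S = i \alpha_u \wedge \bar\alpha_u \wedge [F_b]$ is positive, of bidimension $(n-1,n-1)$. It is closed because $\alpha_u$ is closed. By (L1) and \eqref{e.metric},
\begin{equation} \label{e.energy}
\int_{F_b \cap \BB(r)} |\alpha_u|^2 \beta^n \leq C \int_{\BB(r)} S \wedge \beta^{n-1}
\leq C r^{2n-2} \int_{\BB(r_0)} S \wedge \omega^{n-1} \leq C r^{2n-2} \|u\|^2.
\end{equation}
The lemma follows from \eqref{e.volume}, \eqref{e.energy} and the Cauchy--Schwarz inequality.
\end{proof}

Fix a smooth function $\chi: \C^{2n} \to [0,1]$ which equals $1$ on $\BB(1/2)$ and has compact support in $\BB(1)$. For $0 < r < r_0$, extend the form $\eta_r = \chi(z/r) \beta^n$ by zero to $X$, and define
$$
M_r(b) = \int_{F_b} \eta_r \qquad (b \in B^{\circ}).
$$

\begin{Lem} \label{l.variation}
If $\gamma$ is a smooth path in $B^{\circ}$, then
$$
\Big| \frac{d}{ds} M_r(\gamma(s)) \Big| \leq C r^{2n-2} \| \gamma'(s) \|.
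$$
\end{Lem}

\begin{proof}
Write $F = F_{\gamma(s)}$ and $u = \gamma'(s)$. Over $B^{\circ}$, the map $f$ is a smooth fiber bundle with compact fibers. By Cartan's formula and Stokes' theorem,
$$
\frac{d}{ds} M_r(\gamma(s)) = \int_F \iota_V \, d\eta_r ,
$$
where $V$ is a lift of $u$ along $F$. The restriction of $\iota_V d\eta_r$ to $F$ is independent of the lift, since $d\eta_r$ has degree $2n+1$. On $\BB(r_0)$ we may therefore take $V$ orthogonal to $F$.

We claim that $|V| \leq C |\alpha_u|$. At a point of $F \cap \BB(r_0)$, extend $\alpha_u$ to a linear form on $\C^{2n}$ of the same norm, and write this form as $\iota_W \sigma$. Then $|W| \leq C|\alpha_u|$. The form $\iota_{V-W}\sigma$ vanishes on the tangent space of $F$. This space is Lagrangian, so it contains $V - W$. Hence $|V| \leq |W|$, proving the claim.

The form $d\eta_r$ is supported in $\BB(r)$, and $|d\eta_r| \leq C/r$. Thus the derivative is bounded in absolute value by $C r^{-1} \int_{F \cap \BB(r)} |\alpha_u| \beta^n$. Now apply Lemma \ref{l.ball}.
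\end{proof}

\subsection{The distance estimate}

\begin{Thm} \label{t.distance}
Let $f: X \to B$ be a Lagrangian fibration, and let $K \subset B$ be compact. There is a constant $C$ such that for all $b, b' \in K$ and all $y \in F_b$,
$$
\dist(y, F_{b'})^2 \leq C \, d(b,b').
$$
\end{Thm}

\begin{proof}
Let $\delta = \dist(y,F_{b'})$. We may assume $\delta > 0$. The number $\delta$ is at most the diameter of $f^{-1}(K)$ in $X$. Hence there is a constant $c_0$, independent of $y$, $b$ and $b'$, such that $r = c_0\delta$ is less than $r_0$, and the closure of the coordinate ball $\BB(r)$ about $y$ does not meet $F_{b'}$. Let $\gamma$ be an admissible path from $b$ to $b'$.

The image under $f$ of the closure of $\BB(r)$ is a compact set not containing $b'$. Therefore $M_r(\gamma(s)) = 0$ for $s$ near $1$.

Since $f$ is open, $f(\BB(r/4))$ is a neighborhood of $b$. So for $s > 0$ near $0$, the smooth fiber $F_{\gamma(s)}$ contains a point $y'$ of $\BB(r/4)$. The ball of radius $r/4$ about $y'$ lies in $\BB(r/2)$, where $\eta_r = \beta^n$. By (L2), $M_r(\gamma(s)) \geq c\, r^{2n}$.

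Comparing these two values by means of Lemma \ref{l.variation}, we obtain
$$
c \, r^{2n} \leq C r^{2n-2} \length(\gamma).
$$
Thus $\delta^2 \leq C \length(\gamma)$, and we take the infimum over $\gamma$.
\end{proof}

\begin{Rem}
The path $\gamma$ need not stay in $K$, since Lemmas \ref{l.ball} and \ref{l.variation} hold on all of $B^{\circ}$. Interchanging $b$ and $b'$ shows that the Hausdorff distance between $F_b$ and $F_{b'}$ is at most $C\, d(b,b')^{1/2}$. The exponent $1/2$ cannot be increased (Example \ref{ex.IV}).
\end{Rem}

\section{Degeneration along a disc} \label{s.disc}
Let $g$ be a holomorphic map from a neighborhood of the closed unit disc to $B$, such that $g(t) \in B^{\circ}$ for $0 < |t| \leq 1$. In this section we estimate $d(g(0),g(t))$. The arguments are of a standard kind in Hodge theory (cf.~\cite{Sch:73}, \cite{ToZh:20}). We give them in full, because the class of $\omega$ need not be rational and we need the precise exponent.

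\subsection{Periods and monodromy}
Write $\alpha_t$ for the form $\alpha_{g'(t)}$ on $F_{g(t)}$, and set $h(t) = \|g'(t)\|^2$.

\begin{Lem} \label{l.area}
The function $h$ is integrable on the punctured unit disc.
\end{Lem}

\begin{proof}
Let $Z = \{ (t,y) \mid f(y) = g(t) \} \subset \C \times X$. This is an analytic set of pure dimension $n+1$, proper over the domain of $g$. Its part $Z^*$ over the punctured disc is smooth. At a point of $Z^*$, the pullback of $\sigma$ vanishes on the tangent space of the fiber, so it equals $dt \wedge \alpha_t$, for any extension of $\alpha_t$ to the tangent space of $Z^*$. By Fubini's theorem,
$$
\int_{0<|t|<1} h(t) \, i \, dt \wedge d\bar t = \int_{Z^*} \sigma \wedge \bar\sigma \wedge \omega^{n-1}.
$$
The right side is finite by (L3).
\end{proof}

Let $\HH$ be the upper half plane, and write $t = e^{2\pi i \tau}$ with $\tau \in \HH$. Over $\HH$ we can identify the spaces $H^1(F_{g(t)},\C)$ with a fixed vector space $E$. This space has an integral lattice of rank $2n$ and a real symplectic form
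$$
Q(\xi,\xi') = \int \xi \wedge \xi' \wedge \omega^{n-1}.
$$
The subspaces $H^{1,0}(F_{g(t)})$ give a holomorphic family of $n$-dimensional subspaces $E_{\tau} \subset E$, on which $iQ(\xi,\bar\xi)$ is positive definite. The classes of the $\alpha_t$ give a holomorphic function $P: \HH \to E$, with
\begin{equation} \label{e.period}
P(\tau) \in E_{\tau}, \qquad h(t) = iQ(P(\tau), \overline{P(\tau)}).
\end{equation}
The monodromy is an automorphism $T$ of $E$ which preserves $Q$ and the lattice. We choose its direction so that $E_{\tau+1} = T E_{\tau}$ and $P(\tau+1) = TP(\tau)$. Fix a norm $|\cdot|$ on $E$.

\begin{Lem} \label{l.harnack}
$(1)$ There is a constant $C$ such that for all $\tau \in \HH$ and $\xi \in E_{\tau}$,
$$
|\xi|^2 \leq C \, \frac{1 + |\tau|^2}{\im \tau} \; iQ(\xi,\bar\xi).
$$

$(2)$ Each eigenvalue of $T$ is a root of unity, whose order $\ell$ satisfies $\varphi(\ell) \leq 2n$.
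\end{Lem}

\begin{proof}
(1) Choose a real symplectic basis, and write $\xi = (p,q) \in \C^n \times \C^n$, so that $iQ(\xi,\bar\xi) = 2 \im (\bar p \cdot q)$. By positivity, $E_{\tau}$ is the graph $q = A(\tau) p$ of a holomorphic matrix function $A$. For fixed $p \neq 0$, the function $v_p(\tau) = 2 \im(\bar p \cdot A(\tau)p)$ is positive and harmonic, and $v_p(i) \geq c|p|^2$. Harnack's inequality on $\HH$ gives
$$
v_p(i) \leq \frac{1+|\tau|^2}{\im \tau} \, v_p(\tau).
$$
This bounds $|p|^2$ as required. Since $E_{\tau}$ is also a graph over the $q$-coordinates, the same argument bounds $|q|^2$.

(2) Let $\xi \in E_i$. Applying (1) to $T^k\xi \in E_{i+k}$ shows that $|T^k\xi| = O(k)$ as $k \to \infty$. Since $T$ is real and $E = E_i \oplus \overline{E_i}$, all eigenvalues of $T$ have absolute value at most $1$. The characteristic polynomial of $T$ is a monic integer polynomial of degree $2n$ with nonzero constant term. By Kronecker's theorem its roots are roots of unity. If one has order $\ell$, the polynomial is divisible by the $\ell$-th cyclotomic polynomial, so $\varphi(\ell) \leq 2n$.
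\end{proof}

\subsection{The length of a radius}

\begin{Prop} \label{p.disc}
Let $\ell$ be the largest order of an eigenvalue of $T$. Then $\ell \leq N(n)$, and as $t \to 0$,
$$
d(g(0),g(t)) = O\big( |t|^{1/\ell} \, |\log |t||^{2n} \big).
$$
\end{Prop}

\begin{proof}
The first assertion is Lemma \ref{l.harnack}(2). Write $T = e^{2\pi i L}$, where the eigenvalues of $L$ lie in $(-1,0]$. They are rational numbers with denominators at most $\ell$, so they lie in $[-1+1/\ell, \, 0]$. We have
$$
P(\tau) = e^{2\pi i \tau L} G(t),
$$
where $G$ is single-valued and holomorphic on the punctured disc. We claim that $G$ extends holomorphically to $0$.

Restrict $\tau$ to the strip $0 \leq \re \tau < 1$, $\im \tau \geq 1$, so that we can view $\tau$ and $P$ as functions on a small punctured disc. Let $\mu$ be the area measure on this disc divided by $|\log |t||$. By Lemma \ref{l.harnack}(1), $|P|^2 \leq C |\log|t|| \, h$. Hence $P \in L^2(\mu)$, by Lemma \ref{l.area}. Any holomorphic function on the punctured disc which is in $L^2(\mu)$ extends to $0$. Indeed, the terms of its Laurent series are orthogonal on each circle, and $t^j \notin L^2(\mu)$ for $j \leq -1$.

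To prove the claim we may project to a generalized eigenspace of $L$, and so assume that $L = \lambda + J$, where $\lambda \in (-1,0]$ and $J^{2n} = 0$. We show by descending induction on $j$ that $J^jG$ extends to $0$. This is clear for $j \geq 2n$. If it holds for all exponents greater than $j$, then
$$
e^{2\pi i \tau \lambda} J^j G = J^j P + O\big(|t|^{\lambda} |\log|t||^{2n}\big).
$$
The right side is in $L^2(\mu)$, because $\lambda > -1$. Since $|e^{2\pi i\tau\lambda}| = |t|^{\lambda} \geq 1$, the function $J^jG$ is in $L^2(\mu)$, and therefore extends. This proves the claim.

By the claim and \eqref{e.period},
$$
\|g'(t)\| \leq C|P(\tau)| \leq C |t|^{-1+1/\ell} \, |\log|t||^{2n}.
$$
Integrating along the radius from $0$ to $t$ completes the proof.
\end{proof}

\section{Multiplicities and Hilbert series} \label{s.mult}
In this section we fix a Lagrangian fibration $f: X \to B$ and a point $b_0 \in B$. We write $R = \co_{B,b_0}$, and $\fm$ for its maximal ideal.

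\subsection{The density}
For $b \in B^{\circ}$, let $\rho(b) = \min(1, d(b_0,b))$. For each positive integer $k$, let $\fa_k$ be the ideal of germs $\psi \in R$ such that
$$
|\psi| \leq C\rho^k \quad \mbox{on } U \cap B^{\circ},
$$
for some neighborhood $U$ of $b_0$ and some constant $C$.

Choose coordinates centered at $b_0$. The map $f$ is Lipschitz near the compact set $F_{b_0}$. So for $b \in B^{\circ}$ near $b_0$ and $y \in F_b$, Theorem \ref{t.distance} gives $|b|^2 \leq C \dist(y,F_{b_0})^2 \leq C\rho(b)$. Therefore
\begin{equation} \label{e.contain}
\fm^{2k} \subset \fa_k,
\end{equation}
and the following number is finite.

\begin{Def} \label{d.density}
The density of $f$ at $b_0$ is
$$
\Theta(b_0) = \limsup_{k \to \infty} \frac{n!}{k^n} \dim R/\fa_k.
$$
\end{Def}

If $b_0 \in B^{\circ}$, then $\fa_k = \fm^k$ and $\Theta(b_0) = 1$. In general we can bound the density from below by using arcs. Given positive integers $d_1, \ldots, d_n$ and $a \in \C^n$, define, in our coordinates,
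$$
g_a(t) = (a_1 t^{d_1}, \ldots, a_n t^{d_n}).
$$
For general $a$, we have $g_a(t) \in B^{\circ}$ for all small $t \neq 0$. It suffices that $a$ not be a zero of the weighted initial form of some nonzero germ vanishing on $D$.

\begin{Lem} \label{l.arcs}
Let $s > 0$. Suppose that for all $a$ in a nonempty open subset of $\C^n$, we have $g_a(t) \in B^{\circ}$ and $\rho(g_a(t)) = O(t^s |\log t|^{2n})$ as $t \to 0$ through positive real numbers. Then
$$
\Theta(b_0) \geq \frac{s^n}{d_1 \cdots d_n}.
$$
\end{Lem}

\begin{proof}
Give the $i$-th coordinate weight $d_i$. Let $\psi \in \fa_k$ be nonzero, of weighted order $j$. Choose $a$ in the open set such that the weighted initial form of $\psi$ does not vanish at $a$. For small $t > 0$,
$$
c\, t^j \leq |\psi(g_a(t))| \leq C t^{sk} |\log t|^{2nk},
$$
so $j \geq sk$. Hence the monomials of weight less than $sk$ are linearly independent modulo $\fa_k$. Their number is $(sk)^n/(n! \, d_1 \cdots d_n) + O(k^{n-1})$.
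\end{proof}

\subsection{The multiplicity inequality}

\begin{Thm} \label{t.sharp}
For every point $x$ of $F_{b_0}$,
$$
\mult(F_{b_0},x) \, \Theta(b_0) \leq 2^n.
$$
\end{Thm}

\begin{proof}
Let $m = \mult(F_{b_0},x)$. Choose coordinates $z$ on $X$ centered at $x$, and let $Y$ be a slice to $F_{b_0}$. By Lemma \ref{l.slice}(2) and Theorem \ref{t.distance},
\begin{equation} \label{e.slice}
|z|^2 \leq C \rho(f(z))
\end{equation}
for all $z \in Y$ near $0$ such that $f(z) \in B^{\circ}$.

Let $S = \co_{Y,0}$, with maximal ideal $\fn$. By Lemma \ref{l.slice}(1), the germ $f|_Y$ is finite, and $\dim S/\fm S = m$. Since $R$ and $S$ are regular of dimension $n$, the ring $S$ is a free $R$-module of rank $m$. Let $e_1, \ldots, e_m$ be a basis. The trace $\Tr: S \to R$ is given by
$$
\Tr(\psi)(b) = \sum_{z} \psi(z),
$$
where $z$ runs over the $m$ preimages of $b$ in $Y$ near $0$, counted with multiplicity. If $\psi \in \fn^{2k}$, then by \eqref{e.slice}, each term is bounded by $C\rho(b)^k$ for $b \in B^{\circ}$ near $b_0$. Hence $\Tr(\fn^{2k}) \subset \fa_k$, and we obtain an $R$-linear map
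$$
\phi_k: S/\fn^{2k} \to (R/\fa_k)^m, \qquad \psi \mapsto (\Tr(\psi e_1), \ldots, \Tr(\psi e_m)).
$$

The element $\delta = \det(\Tr(e_ie_j))$ of $R$ is nonzero, because the extension of fraction fields is separable. By Cramer's rule, $\delta$ annihilates the cokernel of $\phi_k$. In view of \eqref{e.contain}, the cokernel is a quotient of $(R/(\fm^{2k} + \delta R))^m$, so its dimension is $O(k^{n-1})$. Therefore
$$
m \dim R/\fa_k \leq \dim S/\fn^{2k} + O(k^{n-1}) = \frac{(2k)^n}{n!} + O(k^{n-1}).
$$
Multiplying by $n!/k^n$ and taking the upper limit gives the result.
\end{proof}

\subsection{Bounds depending only on the dimension}

\begin{Thm} \label{t.finite}
Fix $n$. As $f: X \to B$ ranges over all Lagrangian fibrations with $\dim X = 2n$, $b_0$ over $B$, and $x$ over $F_{b_0}$, the following hold.

$(1)$ $\Theta(b_0) \geq N(n)^{-n}$, and $\mult(F_{b_0},x) \leq (2N(n))^n$.

$(2)$ The germ of $F_{b_0}$ at $x$ has at most $(2N(n))^n$ irreducible components.

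$(3)$ The Hilbert series $H(F_{b_0},x)$ takes only finitely many values.
\end{Thm}

\begin{proof}
Take $d_1 = \cdots = d_n = 1$. For general $a$, we can apply Proposition \ref{p.disc} to the line $g_a$, after rescaling the parameter. Thus the hypothesis of Lemma \ref{l.arcs} holds with $s = 1/N(n)$. This gives the first inequality of (1), and the second then follows from Theorem \ref{t.sharp}.

The germ of $F_{b_0}$ at $x$ has pure dimension $n$, so each of its components contributes at least $1$ to the multiplicity. Hence (2) follows from (1).

A theorem of Srinivas and Trivedi \cite{SrTr:97} states that the Cohen--Macaulay local rings of a given dimension and multiplicity have only finitely many Hilbert functions. The ring $\co_{F_{b_0},x}$ is a complete intersection of dimension $n$, so (3) also follows from (1).
\end{proof}

The first few values of $N(n)$ are $6$, $12$, $18$, $30$. More information about the monodromy gives a better bound.

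\begin{Cor} \label{c.monodromy}
Let $d_1, \ldots, d_n$ be positive integers. Suppose that for all $a$ in a nonempty open set, $g_a(t) \in B^{\circ}$ for small $t \neq 0$, and each eigenvalue of the monodromy along $g_a$ has order at most $\ell$. Then for all $x \in F_{b_0}$,
$$
\mult(F_{b_0},x) \leq \frac{2^n}{\Theta(b_0)} \leq (2\ell)^n d_1 \cdots d_n.
$$
In particular, if the monodromy along a general line through $b_0$ is unipotent, then $\mult(F_{b_0},x) \leq 2^n$.
\end{Cor}

\begin{proof}
By Proposition \ref{p.disc}, we can take $s = 1/\ell$ in Lemma \ref{l.arcs}. Now apply Theorem \ref{t.sharp}.
\end{proof}

\subsection{Fibrations with a $\C^*$-action}

\begin{Cor} \label{c.weights}
Let $B = \C^n$, with a linear action of $\C^*$ with positive weights $d_1, \ldots, d_n$. Suppose that $\C^*$ acts holomorphically on $X$, that $f$ is equivariant, and that $t^*\sigma = t^s\sigma$ for some $s > 0$. Then for all $x \in F_0$,
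\begin{equation} \label{e.weights}
\mult(F_0,x) \leq \frac{2^n}{\Theta(0)} \leq \prod_{i=1}^n \frac{2d_i}{s}.
\end{equation}
If $x$ is a fixed point and $\C^*$ acts on $T_xX$ by scalars, then both inequalities are equalities.
\end{Cor}

\begin{proof}
For $u$ tangent to $B^{\circ}$, we have $t^*\alpha_{t_*u} = t^s\alpha_u$. Since $\C^*$ is connected, $t^*\omega$ is cohomologous to $\omega$. Hence $\|t_*u\| = |t|^s\|u\|$. It follows that for $a \in B^{\circ}$, the function $\|g_a'(t)\|$ is a constant multiple of $|t|^{s-1}$, so $\rho(g_a(t)) = O(|t|^s)$. Lemma \ref{l.arcs} and Theorem \ref{t.sharp} now give \eqref{e.weights}.

Suppose that $\C^*$ acts on $T_xX$ by scalars. Since $\sigma$ has weight $s$, the weight on $T_xX$ is $s/2$. Choose coordinates at $x$ in which the action of the unit circle is linear. In these coordinates the $i$-th component of $f$ is a homogeneous polynomial of degree $2d_i/s$. By B\'ezout's theorem, $\mult(F_0,x)$ is the product of these degrees.
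\end{proof}

\section{Examples} \label{s.examples}
In this section we examine the sharpness of our estimates. We will use the fact that a relatively minimal elliptic surface without multiple fibers has trivial canonical bundle over a small disc in the base. Each nonmultiple fiber in Kodaira's list therefore occurs in a Lagrangian fibration $\pi: \Sigma \to \Delta$, where $\Delta$ is a disc and $\Sigma$ is open in a projective surface.

\begin{example} \label{ex.IV}
Let $f(u,v) = uv(u+v)$ and $\sigma = du \wedge dv$. Resolve the base points of the corresponding pencil of plane cubics, and remove the fiber at infinity, which is the polar divisor of $\sigma$. We obtain a Lagrangian fibration over $\C$ whose central fiber has type $IV$. Corollary \ref{c.weights} applies to the dilation action, with $d_1 = 3$ and $s = 2$. It gives $\Theta(0) = 2/3$, and equality holds in Theorem \ref{t.sharp} at the triple point.

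For small $u$, the distance from $y = (u,u)$ to $F_0$ is at least $c|u|$, whereas $d(f(y),0) = O(|u|^2)$ by the proof of Corollary \ref{c.weights}. So the exponent $2$ in Theorem \ref{t.distance} cannot be lowered.
\end{example}

\begin{example} \label{ex.hilb}
Let $\pi: \Sigma \to \Delta$ be as above, with a single singular fiber, over $0$. The Hilbert scheme $X = \Sigma^{[n]}$ is K\"ahler and holomorphic symplectic \cite{Bea:83}. The map $\pi$ induces a Lagrangian fibration from $X$ to the $n$-th symmetric power of $\Delta$, on which we use the elementary symmetric functions as coordinates. Let $d_j = j$. For general $a$, the point $g_a(t)$ corresponds to $\{ t\zeta_1, \ldots, t\zeta_n \}$, where the $\zeta_i$ are distinct and nonzero. The fiber over this point is $\prod_i \pi^{-1}(t\zeta_i)$. Thus the monodromy along $g_a$ is the direct sum of $n$ copies of the monodromy of $\pi$.

Suppose that $\pi^{-1}(0)$ has type $I_n^*$. The eigenvalues of the monodromy then equal $-1$, so by Corollary \ref{c.monodromy},
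$$
\mult(F_0,x) \leq \frac{2^n}{\Theta(0)} \leq 4^n n!.
$$
The fiber $\pi^{-1}(0)$ has $n$ points at which $\pi = u^2v^2$ in local coordinates. Let $x \in X$ be the reduced subscheme consisting of these points. Near $x$, the fiber $F_0$ is defined by the elementary symmetric functions of $u_1^2v_1^2, \ldots, u_n^2v_n^2$. These are homogeneous of degrees $4, 8, \ldots, 4n$, so $\mult(F_0,x) = 4^n n!$. Hence the constant $2^n$ in Theorem \ref{t.sharp} is optimal for every $n$.
\end{example}

\begin{Rem}
Let $\mu(n)$ be the largest multiplicity of a point of a fiber of a Lagrangian fibration with $\dim X = 2n$. We have shown that
$$
4^n n! \leq \mu(n) \leq (2N(n))^n.
$$
For large $\ell$ we have $\varphi(\ell) \geq c\,\ell/\log\log\ell$ \cite[Theorem 328]{HaWr:79}, so $N(n) = O(n\log\log n)$. Therefore $\log \mu(n) \sim n \log n$. We have not determined $\mu(n)$ exactly. For $n = 1$ our upper bound is $12$, while Kodaira's list shows that $\mu(1) = 11$, attained on the fiber of type $II^*$.
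\end{Rem}

\begin{example}
Let $X$ be the moduli space of stable Higgs bundles of rank $r$, and of a fixed degree prime to $r$, on a smooth projective curve of genus $g \geq 2$. The Hitchin map is a Lagrangian fibration with $n = r^2(g-1)+1$. It satisfies the hypotheses of Corollary \ref{c.weights} with $s = 1$. The weight $1$ occurs $g$ times in the base, and for $2 \leq j \leq r$, the weight $j$ occurs $(2j-1)(g-1)$ times (see \cite{HaHi:22} and the references there). Hence every point $x$ of the global nilpotent cone $F_0$ satisfies
$$
\mult(F_0,x) \leq 2^n \prod_{j=2}^r j^{(2j-1)(g-1)}.
$$
The product on the right is the multiplicity of $F_0$ at a very stable bundle with zero Higgs field. Thus no point of the nilpotent cone, however many components pass through it, has multiplicity more than $2^n$ times this number.
\end{example}

\end{document}
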